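\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\mathrm{Vol}}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Mixed-Integer Gr\"unbaum's Inequality]{Mixed-Integer Gr\"unbaum's Inequality\\ and Oertel's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gr\"unbaum's Inequality, Berwald's Inequality, Covariogram, Centerpoints, Mixed-Integer Volume.}
\subjclass{52A40, 52C07; 90C11}

\begin{abstract}
By Gr\"unbaum's inequality, a half-space containing the centroid of a convex body in $\R^d$ contains at least the fraction $(d/(d+1))^d>1/e$ of its volume. Oertel conjectured that every mixed-integer convex set in $\Z^n\times\R^d$ has a point with the same property, at the price of a factor $2^{-n}$. We disprove this conjecture, including its weaker form with the constant $2^{-n}/e$. We also show that it is true up to a factor $12(n+1)$, for every $d$, whereas the general bound known before loses a factor of order $d$. The proof uses a lattice covariogram and a Berwald-type inequality on the lattice. As an application, mixed-integer convex programs can be solved with a number of oracle queries that is linear in the number of continuous variables.
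\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We work in $\R^n\times\R^d$, where $n,d\geq1$, and write its points as $w=(x,y)$. Lebesgue measure on $\R^d$ is denoted by $\vol_d$, the cardinality of a finite set $A$ by $\#A$, and the indicator function of a set $A$ by $\chi_A$. We put $a_+=\max\{a,0\}$. A \textit{convex body} is a compact, convex set with non-empty interior, and half-spaces are always closed. A non-negative function $f$ is \textit{log-concave} if $f((1-\lambda)w+\lambda w')\geq f(w)^{1-\lambda}f(w')^\lambda$ for all $w,w'$ and all $\lambda\in(0,1)$.

The classical inequality of Gr\"unbaum \cite{Gru} states that, if a half-space $H$ contains the centroid of a convex body $K\subset\R^d$, then
\begin{equation}\label{eq:grunbaum}
\vol_d(K\cap H)\geq\gamma_d\vol_d(K),\qquad\text{where }\gamma_d=\left(\frac{d}{d+1}\right)^d>\frac1e.
\end{equation}
For a log-concave density and its barycenter, the same holds with the constant $1/e$; see \cite{LV}. Like Berwald's inequality \cite{Ber}, this comes from the fact that distribution functions inherit the concavity of a measure. Langharst and Putterman \cite{LP} developed this principle for measures with a general concavity. They compare a distribution function with an extremal profile and take Mellin transforms, and by applying this to covariograms they obtain inequalities of Rogers-Shephard and Zhang type. The goal of this paper is to study the mixed-integer volume, which is concave only in a partial sense, and to decide what becomes of \eqref{eq:grunbaum} there.

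Call $f:\R^n\times\R^d\to[0,\infty)$ \textit{admissible} if it is log-concave and bounded, has bounded support, and the measure
$$\mu_f(A)=\sum_{z\in\Z^n}\int_{\R^d}\chi_A(z,y)f(z,y)\,dy$$
is not zero. We denote the total mass of a measure $\mu$ by $|\mu|$. If $f=\chi_C$ for a bounded convex set $C$, we write $\mu_C$; this is the \textit{mixed-integer volume} on $C\cap(\Z^n\times\R^d)$. For $\mu=\mu_f$, the \textit{depth} of a point $w$ and the \textit{maximal depth} are
\begin{align*}
D_\mu(w)&=\inf\{\mu(H):H\text{ is a half-space containing }w\},\\
\delta(\mu)&=\sup\{D_\mu(w):w\in\Z^n\times\R^d,\ f(w)>0\}.
\end{align*}
The best constant in the mixed-integer version of \eqref{eq:grunbaum} is thus
$$c(n,d)=\inf\left\{\frac{\delta(\mu_C)}{|\mu_C|}:C\subset\R^n\times\R^d\text{ is a convex body with }|\mu_C|>0\right\}.$$
The product of $[0,1]^n$ and a $d$-dimensional simplex shows that $c(n,d)\leq2^{-n}\gamma_d$. Oertel \cite{Oer} conjectured in 2014 that this is the worst case; see also \cite{BO}.

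\begin{conj}[Oertel]\label{conj}
For all $n$ and $d$ one has $c(n,d)\geq2^{-n}\gamma_d$. In particular, $c(n,d)\geq2^{-n}/e$.
\end{conj}

The mixed-integer Helly theorem \cite{Hof,AW} gives
\begin{equation}\label{eq:helly}
c(n,d)\geq\frac{1}{2^n(d+1)},
\end{equation}
see \cite{Oer,BO}. This proves the conjecture for $d=1$, and to our knowledge it is the best bound that has been available for all convex bodies. Other progress concerns bodies whose projection to $\R^n$ is large. Basu and Oertel \cite{BO} verified the conjectured bound when the lattice width exceeds a threshold that is exponential in the dimension. For the bound $2^{-n}/e$, Cristi and Salas \cite{CS} showed that it suffices for the projection to contain a ball of radius polynomial in $n$ and $d$, and Cheng and Basu \cite{CB} reduced this to a linear threshold.

Our first main result is that both statements in Conjecture~\ref{conj} are false.

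\begin{theorem}[The failure of Oertel's conjecture]\label{t:counter}\hfill
\begin{enumerate}
\item If $n\geq88$ and $d\geq2^{96}$, then
$$c(n,d)\leq\frac{1-2^{-97}}{e}\,2^{-n}.$$
\item For every $d\geq13$ and all sufficiently large $n$, one has $c(n,d)<2^{-n}\gamma_d$.
\end{enumerate}
\end{theorem}

\noindent The counterexamples are explicit polytopes. In the basic ones, the projection to $\R^n$ is the convex hull of $[0,1]^n$ and $-e_1,\dots,-e_n$, where $e_1,\dots,e_n$ is the standard basis. The margin by which they violate the conjecture is very small. Our second main result limits how large any violation can be: the factor $d+1$ in \eqref{eq:helly} can be replaced by a factor that does not depend on $d$.

\begin{theorem}[The mixed-integer Gr\"unbaum inequality]\label{t:main}
Let $f$ be admissible. Set $\gamma=\gamma_d$ if $f$ is the indicator function of a convex set, and $\gamma=1/e$ otherwise. Then there is a point $w\in\Z^n\times\R^d$ with $f(w)>0$ such that every half-space $H$ containing $w$ satisfies
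$$\mu_f(H)\geq\frac{\gamma}{12(n+1)\,2^n}\,|\mu_f|.$$
\end{theorem}

Together with the example preceding Conjecture~\ref{conj}, this determines $c(n,d)$ up to a factor of order $n$, uniformly in $d$.

\begin{corollary}[The order of the best constant]\label{cor:order}
For all $n$ and $d$,
$$\frac{1}{12(n+1)}\leq\frac{c(n,d)}{2^{-n}\gamma_d}\leq1.$$
\end{corollary}

The conjecture was motivated by cutting-plane methods, where \eqref{eq:helly} leads to a number of oracle queries that is quadratic in $d$. Theorem~\ref{t:main} brings this down to linear; see Corollary~\ref{cor:oracle}. We do not know whether the factor $n+1$ can be replaced by an absolute constant, nor whether Conjecture~\ref{conj} holds for small $n$.

The proof of Theorem~\ref{t:main} resembles the scheme of \cite{LP}. We bound a covariogram pointwise, pass to its Mellin transform, sum over all centers, and conclude with a Berwald-type inequality. The results of \cite{LP} cannot be quoted directly, since the Minkowski average of two adjacent slices has no mixed-integer volume. Concavity survives only between slices whose positions agree modulo $2$, and this is the source of the factor $2^{-n}$. Three further ingredients are classical: the parity argument goes back to the integer Helly theorem \cite{Doi,Bel,Sca}, the averaging of $K\cap(2p-K)$ over $p$ to Stein \cite{Ste}, and repeated cuts through the centroid to Levin \cite{Lev} and Newman \cite{New}.

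The paper has two further sections. In Section~\ref{sec:grunbaum} we prove Theorem~\ref{t:main} and apply it to optimization. In Section~\ref{sec:counter} we construct the polytopes of Theorem~\ref{t:counter}.

\section{Generalizations of Gr\"unbaum's Inequality}\label{sec:grunbaum}
Throughout this section $f$ is admissible, $\gamma$ is as in Theorem~\ref{t:main}, and we abbreviate $\mu=\mu_f$ and $\delta=\delta(\mu)$. The mass of the slice over $z\in\Z^n$ is
$$m(z)=\int_{\R^d}f(z,y)\,dy.$$
The function $m$ has finite support, and its sum is $|\mu|$. By the Pr\'ekopa-Leindler inequality \cite{Pre},
\begin{equation}\label{eq:mid}
m(p)^2\geq m(z)\,m(2p-z)\qquad\text{for all }p,z\in\Z^n.
\end{equation}
A \textit{parity class} is one of the $2^n$ cosets of $2\Z^n$ in $\Z^n$. Two lattice points have a lattice midpoint exactly when they lie in the same parity class. The following is our substitute for the covariogram.

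\begin{definition}
For $t>0$ let $L_t=\{z\in\Z^n:m(z)>t\}$. The \textit{lattice covariogram} at $p\in\Z^n$ and its Mellin transform at the exponent $2$ are
$$g_p(t)=\#\big(L_t\cap(2p-L_t)\big),\qquad\mathcal M(p)=\int_0^\infty t\,g_p(t)\,dt.$$
\end{definition}

By \eqref{eq:mid}, $g_p(t)=0$ for $t\geq m(p)$. The layer cake formula gives, for $s\geq0$,
\begin{equation}\label{eq:layer}
\int_s^\infty g_p(t)\,dt=\sum_{z\in\Z^n}\big(\min\{m(z),m(2p-z)\}-s\big)_+.
\end{equation}
We will estimate $\sum_p\mathcal M(p)$ from both sides.

The lower estimate starts from a reverse H\"older inequality. For a log-concave function $h$ on $\R^n$, comparing $h$ with its values on segments issuing from the maximum gives $\|h\|_\infty^{1/2}\int h^{1/2}\leq2^n\int h$. This Berwald-type inequality has a lattice version that holds one parity class at a time.

\begin{lemma}[The Berwald inequality on a parity class]\label{l:berwald}
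Let $P$ be a parity class and let $M_P=\max_{z\in P}m(z)$. Then
$$\sum_{z\in P}\sqrt{M_P\,m(z)}\leq|\mu|.$$
\end{lemma}
\begin{proof}
Choose $z_P\in P$ with $m(z_P)=M_P$. The map $z\mapsto(z+z_P)/2$ is an injection of $P$ into $\Z^n$, and $\sqrt{M_P\,m(z)}\leq m((z+z_P)/2)$ by \eqref{eq:mid}. Summing over $z\in P$ proves the claim.
\end{proof}

\begin{lemma}[The total mass of the covariogram]\label{l:lower}
One has
$$\sum_{p\in\Z^n}\mathcal M(p)\geq\frac{|\mu|^2}{2^{n+3}(n+1)\log2}.$$
\end{lemma}
\begin{proof}
Let $N_P(t)=\#(L_t\cap P)$. Below, $P$ runs over the parity classes with $M_P>0$. Counting ordered pairs of points of $L_t$ that have a lattice midpoint, we find
\begin{equation}\label{eq:pairs}
\sum_{p\in\Z^n}g_p(t)=\sum_PN_P(t)^2.
\end{equation}
Also, $\sum_P\int_0^{M_P}N_P(t)\,dt=|\mu|$. Put $\tau=4^{-n-1}$. Since a minimum is at most a geometric mean, Lemma~\ref{l:berwald} yields
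$$\int_0^{\tau M_P}N_P(t)\,dt=\sum_{z\in P}\min\{m(z),\tau M_P\}\leq\sqrt\tau\,|\mu|=2^{-n-1}|\mu|.$$
There are at most $2^n$ classes, so these integrals add up to at most $|\mu|/2$. By the Cauchy-Schwarz inequality and \eqref{eq:pairs},
\begin{align*}
\frac{|\mu|^2}{4}&\leq\left(\sum_P\int_{\tau M_P}^{M_P}N_P(t)\,dt\right)^2\\
&\leq\left(\sum_P\int_{\tau M_P}^{M_P}\frac{dt}{t}\right)\left(\sum_P\int_0^\infty t\,N_P(t)^2\,dt\right)
\leq2^n(n+1)\log4\sum_{p\in\Z^n}\mathcal M(p).\qedhere
\end{align*}
\end{proof}

For the upper estimate we compare the covariogram with an exponential profile. Each time the level $t$ drops by a fixed factor, the integral in \eqref{eq:layer} is allowed to grow by only $2\delta$.

\begin{lemma}[The covariogram and the depth]\label{l:upper}
Let $\theta=1-\gamma$ and $p\in\Z^n$. For every integer $k\geq1$,
\begin{equation}\label{eq:profile}
\int_{\theta^km(p)}^\infty g_p(t)\,dt\leq2k\delta.
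\end{equation}
Consequently, $\mathcal M(p)\leq2\delta\,m(p)/\gamma$.
\end{lemma}
\begin{proof}
If $m(p)=0$, then $g_p$ vanishes, so assume $m(p)>0$. Fix $\delta'>\delta$. We construct log-concave functions $f=f_0\geq f_1\geq\cdots$, each of them the product of $f$ and the indicator function of a convex set, whose slice masses $m_k$ satisfy
\begin{equation}\label{eq:cuts}
m_k(p)\leq\theta^km(p)\qquad\text{and}\qquad\sum_{z\in\Z^n}\big(m(z)-m_k(z)\big)\leq k\delta'.
\end{equation}
Suppose that $f_k$ has been constructed. If $m_k(p)=0$, take $f_{k+1}=f_k$. Otherwise, let $y_k$ be the barycenter of $f_k(p,\cdot)$. It lies in the interior of the convex set $\{f_k(p,\cdot)>0\}$, and so $f(p,y_k)>0$. By the definition of $\delta$, there is a half-space $H$ containing $(p,y_k)$ with $\mu(H)\leq\delta'$. Set $f_{k+1}=f_k(1-\chi_H)$. The complement of $H$ is convex, so $f_{k+1}$ has the required form, and the mass removed is at most $\delta'$. The set $\{y:(p,y)\in H\}$ is either $\R^d$ or a half-space containing $y_k$. Gr\"unbaum's inequality, applied to $f_k(p,\cdot)$, therefore gives $m_{k+1}(p)\leq\theta\,m_k(p)$. This proves \eqref{eq:cuts}.

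Write $r_k=m-m_k\geq0$. Since $f_k$ is log-concave, \eqref{eq:mid} holds for $m_k$. Hence, for every $z\in\Z^n$,
\begin{align*}
\min\{m(z),m(2p-z)\}&\leq\min\{m_k(z),m_k(2p-z)\}+r_k(z)+r_k(2p-z)\\
&\leq\theta^km(p)+r_k(z)+r_k(2p-z).
\end{align*}
By \eqref{eq:layer} and \eqref{eq:cuts}, the left-hand side of \eqref{eq:profile} is at most $2k\delta'$. Letting $\delta'$ decrease to $\delta$ gives \eqref{eq:profile}.

Finally, for $0<t\leq m(p)$ we have
$$t\leq m(p)\sum_{k\geq1}(\theta^{k-1}-\theta^k)\,\chi_{(\theta^km(p),\infty)}(t).$$
Indeed, if $\theta^jm(p)<t\leq\theta^{j-1}m(p)$, the right-hand side telescopes to $\theta^{j-1}m(p)$. We multiply by $g_p(t)$, integrate, and use \eqref{eq:profile}:
$$\mathcal M(p)\leq2\delta\,m(p)\sum_{k\geq1}k(\theta^{k-1}-\theta^k)=\frac{2\delta\,m(p)}{1-\theta}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Summing the bound of Lemma~\ref{l:upper} over $p$ and comparing with Lemma~\ref{l:lower}, we obtain
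$$\frac{|\mu|^2}{2^{n+3}(n+1)\log2}\leq\frac{2\delta\,|\mu|}{\gamma},\qquad\text{that is,}\qquad\delta\geq\frac{\gamma\,|\mu|}{16\log2\cdot(n+1)\,2^n}.$$
As $16\log2<12$, the supremum $\delta$ is strictly larger than the bound claimed in the theorem. Thus some $w\in\Z^n\times\R^d$ with $f(w)>0$ has depth at least that bound.
\end{proof}

\subsection{Applications}
Let $Q\subset[-R,R]^{n+d}$ be compact and convex, and let $\varphi:\R^{n+d}\to\R$ be convex. Consider the problem of minimizing $\varphi$ over $Q\cap(\Z^n\times\R^d)$. We make the usual assumptions: there is a minimizer $(z^*,y^*)$ such that the slice $Q^*=\{y:(z^*,y)\in Q\}$ contains a translate of $[-\rho,\rho]^d$, and $\varphi(z^*,\cdot)$ is $M$-Lipschitz on $Q^*$ in the maximum norm. The data are accessed through a first-order oracle. At a point $w\notin Q$ it returns a half-space that contains $w$ and is disjoint from $Q$. At a point $w\in Q$ it returns $\varphi(w)$ and a subgradient.

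Up to a logarithmic factor in the parameters, the number of queries needed in the worst case is known to be at least of order $2^nd$ and at most of order $2^nd(n+d)$; see \cite{Bas,BJKM}. The upper bound comes from using \eqref{eq:helly} in the centerpoint method of \cite{Oer,BO}. With Theorem~\ref{t:main}, the same method has the optimal dependence on $d$.

\begin{corollary}[The number of oracle queries]\label{cor:oracle}
Let $0<\varepsilon\leq2MR$. A point $w\in Q\cap(\Z^n\times\R^d)$ with $\varphi(w)\leq\varphi(z^*,y^*)+\varepsilon$ can be found with at most
$$1+33(n+1)\,2^n\left(n\log(2R+1)+d\log\frac{2MR^2}{\rho\varepsilon}\right)$$
queries.
\end{corollary}
\begin{proof}
Let $\alpha=\varepsilon/(2MR)$ and $G=\{z^*\}\times\big(y^*+\alpha(Q^*-y^*)\big)$. Then $G\subset Q$, the mixed-integer volume of $G$ is at least $(2\rho\alpha)^d$, and $\varphi\leq\varphi(z^*,y^*)+\varepsilon$ on $G$.

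Start from $C_0=[-R,R]^{n+d}$, for which $|\mu_{C_0}|\leq(2R+1)^n(2R)^d$. As long as $|\mu_{C_i}|\geq(2\rho\alpha)^d$, query the point $w_i$ that Theorem~\ref{t:main} provides for $\chi_{C_i}$. If $w_i\notin Q$, let $H_i$ be the half-space returned. If $w_i\in Q$ and $\zeta$ is the subgradient returned, let $H_i=\{w:\langle\zeta,w-w_i\rangle\geq0\}$, which is the whole space when $\zeta=0$. Put $C_{i+1}=C_i\setminus H_i$. This set is bounded and convex. Since $12e<33$,
$$|\mu_{C_{i+1}}|\leq\left(1-\frac{1}{33(n+1)2^n}\right)|\mu_{C_i}|,$$
so the procedure stops within the stated number of queries.

When it stops, some $w'\in G$ lies in some $H_i$. As $w'\in Q$, this $H_i$ came from a subgradient. Hence $w_i\in Q$ and $\varphi(w_i)\leq\varphi(w')$. The best feasible point among those queried is therefore a solution.
\end{proof}

\section{Counterexamples to Oertel's Conjecture}\label{sec:counter}
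Lemma~\ref{l:upper} leaves room for the following situation. A slice may be surrounded by much lighter slices that fall into several groups, with each group cut off by a different half-space. The light slices then add their full mass to $|\mu|$, but only the mass of one group to the depth. In this section we realize this situation at one vertex of the cube.

\subsection{Depth over a Face}
We first record that a half-space can be tilted so as to avoid all slices outside a face.

\begin{lemma}\label{l:face}
Let $C$ be a convex body with $|\mu_C|>0$, and let $Z$ be the set of those $z\in\Z^n$ over which $C$ has a non-empty slice. Let $Z'\subset Z$ be the set where a linear functional $\ell$ on $\R^n$ attains its maximum over $Z$, and let $\mu'$ be the restriction of $\mu_C$ to $Z'\times\R^d$. Then $D_{\mu_C}(w)\leq D_{\mu'}(w)$ for every $w\in Z'\times\R^d$.
\end{lemma}
\begin{proof}
Let $H=\{h\geq0\}$ be a half-space containing $w$, with $h$ affine. For large $A>0$, the set $\{(x,y):h(x,y)+A(\ell(x)-\max_Z\ell)\geq0\}$ is a half-space. It agrees with $H$ on $Z'\times\R^d$, and it misses the finitely many bounded slices over $Z\setminus Z'$. So it contains $w$ and has measure $\mu'(H)$.
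\end{proof}

Apply the lemma to $C'=[0,1]\times C$ with $\ell=\pm x_1$. We get $\delta(\mu_{C'})\leq\delta(\mu_C)$, while $|\mu_{C'}|=2|\mu_C|$. Therefore
\begin{equation}\label{eq:monotone}
2^{n+1}c(n+1,d)\leq2^nc(n,d).
\end{equation}
We will also use a property of simplices. Every point of an $r$-dimensional simplex has a barycentric coordinate that is at least $1/(r+1)$. Consequently,
\begin{equation}\label{eq:simplex}
\begin{gathered}
\text{every point of an $r$-dimensional simplex lies in a half-space}\\
\text{that contains exactly the fraction $\gamma_r$ of its volume.}
\end{gathered}
\end{equation}

\subsection{The Polytopes}
Fix integers $2\leq k<d$ and $N\geq1$, and a number $\eta\in(0,1)$. Put
$$n=(k+1)N,\qquad r=d-k,\qquad\lambda=\frac{1+\eta}{2},\qquad\epsilon=\eta^r,\qquad\sigma=\lambda^r.$$
Write $y\in\R^d$ as $y=(t,u)$ with $t\in\R^k$ and $u\in\R^r$, and set $t_0=k+1-t_1-\cdots-t_k$. In $\R^k$, consider the simplex and its $k+1$ corners
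$$T=\{t:t_0,\dots,t_k\geq0\},\qquad R_j=\{t:0\leq t_i\leq1\text{ for all }i\neq j\},\quad0\leq j\leq k.$$
Each $R_j$ is a parallelotope contained in $T$. Any $k$ of the functions $t_0,\dots,t_k$ form a volume-preserving system of affine coordinates, and so
$$\vol_k(R_j)=1,\qquad\vol_k(T)=\frac{(k+1)^k}{k!},\qquad\vol_k(T\cap\{t_j\geq1\})=\frac{k^k}{k!}.$$
Let $L\subset\R^r$ be a simplex of volume $1$ that contains the origin.

\begin{proposition}\label{p:example}
For $0\leq j\leq k$, let $B_j\subset R_j\times L$ be a convex polytope of volume $\beta>0$. Suppose that every point of $B_j$ lies in a half-space $H\subset\R^d$ with $\vol_d(B_j\cap H)\leq\kappa\beta$. Then there is a convex polytope $C\subset\R^n\times\R^d$, with non-empty interior, such that
\begin{align}
|\mu_C|&=(2^n-1)\beta+n\epsilon+\frac{(k+1)^k}{k!}\,\sigma,\label{eq:mass}\\
\delta(\mu_C)&\leq\max\left\{\kappa\beta,\ N\epsilon+\frac{k^k}{k!}\,\sigma\right\}.\label{eq:depth}
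\end{align}
\end{proposition}
\begin{proof}
Partition $\{1,\dots,n\}$ into sets $I_0,\dots,I_k$ of size $N$. For each non-zero $v\in\{0,1\}^n$, choose an index $j(v)$ such that $v_i=1$ for some $i\in I_{j(v)}$. Let $Z=\{0,1\}^n\cup\{-e_1,\dots,-e_n\}$, and define for $z\in Z$
$$K_z=\begin{cases}
B_{j(z)}&\text{if }z\in\{0,1\}^n\setminus\{0\},\\
R_j\times\eta L&\text{if }z=-e_i\text{ with }i\in I_j,\\
T\times\lambda L&\text{if }z=0.
\end{cases}$$
We call the slices of the first kind \textit{heavy} and those of the second kind \textit{light}. The polytope is
$$C=\conv\bigcup_{z\in Z}\big(\{z\}\times K_z\big).$$

We first determine the lattice points of the projection $\conv Z$. This polytope lies in $[-1,1]^n$, and $-e_i$ is its only point with $x_i=-1$. Hence its lattice points are exactly the points of $Z$, and each $-e_i$ is a vertex. Each non-zero $v\in\{0,1\}^n$ is a vertex as well. Indeed, the functional
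$$\ell_v(x)=2\sum_{i:\,v_i=1}x_i-\sum_{i:\,v_i=0}x_i$$
has its unique maximum over $\{0,1\}^n$ at $v$, where it is at least $2$, while $\ell_v(-e_i)\leq1$ for all $i$. It follows that the slice of $C$ over $z$ is $K_z$ for every $z\in Z\setminus\{0\}$.

Next we show that the slice over $0$ is $K_0$. Write a point $(0,t,u)\in C$ as a convex combination of points of the sets $\{z\}\times K_z$. Let $a$ and $b$ be the total weights of the heavy and of the light slices. The function $x_1+\cdots+x_n$ is at least $1$ on the heavy slices, equals $-1$ on the light ones, and vanishes on the slice over $0$. Thus $a\leq b$, and so $a+b\eta\leq(a+b)\lambda$. Since every $R_j$ lies in $T$ and $0\in L$, we get
$$t\in T,\qquad u\in\big(a+b\eta+(1-a-b)\lambda\big)L\subset\lambda L.$$
All slices are now known, and adding their volumes gives \eqref{eq:mass}.

It remains to bound the depth. If $z\neq0$, then $z$ is a vertex of $\conv Z$, and Lemma~\ref{l:face} applies with $Z'=\{z\}$. So a point of a heavy slice has depth at most $\kappa\beta$, and a point of a light slice has depth at most $\epsilon$. For the slice over $0$ we use the half-spaces
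$$H_j=\Big\{(x,t,u):t_j\geq1+k\sum_{i\in I_j}x_i\Big\},\qquad0\leq j\leq k.$$
They cover this slice, because $t_0+\cdots+t_k=k+1$. We compute $\mu_C(H_j)$ slice by slice.
\begin{itemize}
\item On a heavy slice $K_v$ with $j(v)=j$, membership in $H_j$ requires $t_j\geq k+1$. Since $t_j\leq k+1$ on $T$, this is a null set.
\item On a heavy slice $K_v$ with $j(v)\neq j$, and on a light slice $K_{-e_i}$ with $i\notin I_j$, membership in $H_j$ requires $t_j\geq1$. Since $t_j\leq1$ on these slices, this is again a null set.
\item The $N$ light slices $K_{-e_i}$ with $i\in I_j$ lie in $H_j$ and contribute $N\epsilon$.
\item The slice $K_0$ contributes $\vol_k(T\cap\{t_j\geq1\})\,\sigma=\sigma k^k/k!$.
\end{itemize}
Thus $\mu_C(H_j)=N\epsilon+\sigma k^k/k!$ for every $j$, and \eqref{eq:depth} follows.
\end{proof}

\subsection{The Choice of Parameters}
In view of \eqref{eq:mass} and \eqref{eq:depth}, we want the light slices and $K_0$ together to have mass greater than $\beta$, while the second entry of the maximum in \eqref{eq:depth} stays below the first.

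\begin{proof}[Proof of Theorem~\ref{t:counter}]
For the first claim, let $d\geq2^{96}$ and take
$$k=3,\qquad N=22,\qquad\eta=2^{-8/r},\qquad B_j=R_j\times L.$$
Then $n=88$, $r\geq2^{95}$, $\epsilon=1/256$ and $\beta=1$. By \eqref{eq:simplex}, applied to $L$, we may take $\kappa=\gamma_r$. From $(1+1/r)^{r+1}>e$ we have
$$\frac1e<\gamma_r<\frac{1+2^{-95}}{e}.$$
Next, $\sigma=\frac1{16}\cosh^r\big(\frac{4\log2}{r}\big)$. Since $1\leq\cosh s\leq e^{s^2/2}$ and $(4\log2)^2/2<4$, we obtain $\frac1{16}\leq\sigma\leq\frac1{16}e^{4/r}$. Therefore
$$N\epsilon+\frac92\,\sigma\leq\left(\frac{11}{128}+\frac{36}{128}\right)e^{4/r}=\frac{47}{128}\,e^{4/r}<\frac1e,$$
because $47/128<0.3672$ and $1/e>0.3678$. On the other hand,
$$n\epsilon+\frac{32}{3}\,\sigma\geq\frac{11}{32}+\frac23=1+\frac1{96}.$$
Proposition~\ref{p:example} now gives $\delta(\mu_C)\leq\gamma_r$ and $|\mu_C|\geq2^{88}+\frac1{96}$. Hence
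$$2^{88}c(88,d)\leq\frac1e\cdot\frac{1+2^{-95}}{1+\frac43\cdot2^{-95}}<\frac{1-2^{-97}}{e}.$$
By \eqref{eq:monotone}, the same bound holds for $2^nc(n,d)$ whenever $n\geq88$.

For the second claim, let $d\geq13$ and take $k=2$. The set $R_j\times L$ has volume $1$. It is an affine image of the product of $[0,1]^2$ and the standard simplex of $\R^{d-2}$, and this product contains the standard simplex of $\R^d$. So $R_j\times L$ contains a $d$-dimensional simplex $B_j$ of volume
$$\beta=\frac{(d-2)!}{d!}=\frac{1}{d(d-1)}.$$
By \eqref{eq:simplex} we may take $\kappa=\gamma_d$.

We claim that
\begin{equation}\label{eq:numerics}
8\cdot2^{-d}<\gamma_d\beta\qquad\text{and}\qquad6\cdot2^{-d}<(3\gamma_d-1)\beta.
\end{equation}
The quantity $2^{-d}/\beta=d(d-1)2^{-d}$ decreases for $d\geq13$. It is less than $0.02$ at $d=13$, and less than $0.012$ at $d=14$. The first inequality in \eqref{eq:numerics} then follows from $\gamma_d>1/e$. The second follows from $\gamma_{13}>0.38$ when $d=13$, and from $3/e-1>0.1$ when $d\geq14$.

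As $\eta\to0$, we have $\epsilon\to0$ and $\sigma\to4\cdot2^{-d}$. Choose
$$N=\left\lfloor\frac{\gamma_d\beta-2\sigma}{\epsilon}\right\rfloor.$$
By the first inequality in \eqref{eq:numerics}, this is a positive integer when $\eta$ is small. By construction $N\epsilon+2\sigma\leq\gamma_d\beta$, and so $\delta(\mu_C)\leq\gamma_d\beta$. Moreover,
$$n\epsilon+\frac92\,\sigma\geq3\gamma_d\beta-\frac32\,\sigma-3\epsilon.$$
As $\eta\to0$, the right-hand side tends to $3\gamma_d\beta-6\cdot2^{-d}$, which exceeds $\beta$ by the second inequality in \eqref{eq:numerics}. Thus $|\mu_C|>2^n\beta$ for small $\eta$, and $c(n,d)<2^{-n}\gamma_d$ for $n=3N$. By \eqref{eq:monotone}, the same holds for all larger $n$.
\end{proof}

\end{document}
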